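\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Augment}{\textsf{Augment}}
\newcommand{\Shift}{\textsf{Shift}}
\newcommand{\Swap}{\textsf{Swap}}
\newcommand{\Raise}{\textsf{Raise}}
\newcommand{\Scale}{\textsf{Scale}}

\begin{document}
\title{A Strongly Polynomial-Time Algorithm for\\ Thin Flows with Resetting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a strongly polynomial-time algorithm for computing thin flows
with resetting, the static flows from which Nash flows over time are built.
This settles a question left open by Koch and Skutella in 2009. We treat a thin
flow as a price equilibrium for a family of submodular functions, and relax the
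equilibrium equations by a flow in a complete directed graph, as Iwata,
Fleischer, and Fujishige did for submodular function minimization. The
additional flow absorbs the effect of price changes as well as that of exchange
operations. The algorithm needs only evaluation oracles, and it also solves
connected exchange markets with spending constraint utilities in strongly
polynomial time.
\end{abstract}

\section{Introduction}

Koch and Skutella~\cite{KS} found a combinatorial description of selfish
traffic in the fluid queueing model. A dynamic equilibrium, or Nash flow over
time, evolves in phases, and its derivative within a phase is a static flow of
a special kind. Much of the later theory rests on this
description~\cite{CCL,CCO,OSV}. The standard construction of a dynamic
equilibrium computes one such static flow per phase, and it has been an open
problem whether this can be done in polynomial time.

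Let $G=(N,E)$ be an acyclic directed graph with a source $s$, from which all
nodes are reachable, and a sink $t\ne s$. We are given capacities $\nu_e>0$, a
value $\lambda>0$, and a set $E^*\subseteq E$ of \emph{resetting} arcs. Put
\[
\rho_e(a,b)=
\begin{cases}
b/\nu_e & (e\in E^*),\\
\max\{a,\,b/\nu_e\} & (e\in E\setminus E^*).
\end{cases}
\]
A (normalized) \emph{thin flow with resetting} is a nonnegative $s$--$t$ flow
$\xi$ of value $\lambda$ together with node labels $\ell$ such that $\ell_s=1$
and
\begin{align}
\ell_j&=\min\{\rho_e(\ell_k,\xi_e)\mid e=(k,j)\in E\} &&(j\ne s),
\label{eq:thin1}\\
\ell_j&=\rho_e(\ell_k,\xi_e) &&(e=(k,j)\in E,\ \xi_e>0).
\label{eq:thin2}
\end{align}

Koch and Skutella~\cite{KS} solved the case $E^*=\emptyset$ in polynomial time.
Cominetti, Correa, and Larr\'e~\cite{CCL} proved that a solution always exists
and that its labels are unique. Cominetti, Correa, and Olver~\cite{CCO}
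described steady states by a linear program. Kaiser~\cite{Kaiser} formulated
the general problem as a linear complementarity problem and gave a
polynomial-time algorithm for series-parallel networks. For general networks we
know of no earlier polynomial bound, even a weakly polynomial one.

We give a strongly polynomial-time algorithm for all networks. We read the
labels as prices. Each node chooses a point of a base polyhedron greedily with
respect to the order of the prices, and the chosen points, weighted by the
prices, must balance.

Our main tool comes from the algorithm of Iwata, Fleischer, and
Fujishige~\cite{IFF} for minimizing a submodular function. It represents a base
by linear orderings and adds to it the boundary of a flow in a complete
directed graph with small capacities, a relaxation that goes back
to~\cite{Iwata97,FIM}. When a cut blocks all augmenting paths, the algorithm
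exchanges elements across the cut and cancels the change of the base by
withdrawing flow from the cut. This creates residual capacity and disturbs no
excess.

In our problem the submodular function depends on the unknown prices, and only
elements with equal labels may be exchanged. When no exchange is possible, it is
natural to raise the prices on one side of the cut by a common factor, as in
ascending-price algorithms for markets~\cite{DM,BGH}. The difficulty is that
the traffic through the cut may be arbitrarily large in comparison with the
excesses. A tiny price increase then creates new excesses on both sides. We show
that the change consists of a flow in one direction across the cut and a
remainder that does not depend on the amount of traffic. The complete graph
absorbs the first part just as it absorbs an exchange, and the remainder can be
charged to the growth of the prices.

To reach an exact solution, we follow~\cite{IFF} in collecting precedence
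relations and contracting their cycles. A proximity lemma shows that an
approximate equilibrium reveals a new relation between the equilibrium labels.
After each discovery we restart from prices obtained by solving a system with
two variables per inequality. This way of restarting is due to Garg and
V\'egh~\cite{GV}, whose algorithm for linear exchange markets is, together
with~\cite{IFF}, the closest predecessor of ours.

Our model also contains exchange markets with spending constraint
utilities~\cite{DV}. Bei, Garg, and Hoefer~\cite{BGH} solved these in weakly
polynomial time, and strongly polynomial bounds were known for linear
utilities~\cite{GV} and for Fisher markets~\cite{Vegh}. We obtain a strongly
polynomial bound under a connectivity assumption.

Section~\ref{sec:pre} introduces the equilibrium problem and reduces thin flows
to it. Section~\ref{sec:scale} computes approximate equilibria, and
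Section~\ref{sec:strong} uses them to find an exact one. Markets and remaining
questions are treated in Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:pre}

Let $V$ be a finite set, and let $n\ge2$ be an upper bound on $|V|$. For
$x\in\R^V$ we write $x(X)=\sum_{v\in X}x(v)$. The \emph{level sets} of
$\ell\in\R^V$ are the sets $\{v\mid \ell_v\ge\theta\}$ with $\theta\in\R$. They
include $\emptyset$ and $V$.

A function $f:2^V\to\R$ is \emph{submodular} if
$f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)$ for all $X,Y$. Suppose that
$f(\emptyset)=0$. The base polyhedron $\B(f)$ consists of the vectors $y$ with
$y(V)=f(V)$ and $y(X)\le f(X)$ for all $X$. A set is \emph{tight} for $y$ if
equality holds. A linear ordering of $V$ \emph{generates} the vector given by
$y(v)=f(X\cup\{v\})-f(X)$, where $X$ is the set of predecessors of $v$. By the
greedy theorem~\cite{Edmonds,Fujishige}, this vector lies in $\B(f)$, and a
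base maximizes $\sum_v\ell_vy(v)$ over $\B(f)$ if and only if all level sets of
$\ell$ are tight for it.

An \emph{instance} consists of a partition of $V$ into nonempty \emph{blocks}
$V_j$ indexed by \emph{nodes} $j\in N$, a number $g_v>0$ for each $v\in V$, and
a submodular function $f_j:2^V\to\R$ for each $j\in N$. For $J\subseteq N$ we
put $V_J=\bigcup_{j\in J}V_j$ and $x[J]=x(V_J)$, and we write $x[j]$ for
$x(V_j)$. We assume the following.
\begin{description}
\item[(A1)] $f_j(\emptyset)=f_j(V)=0$, and $f_j(\{v\})\le0$ for $v\notin V_j$.
\item[(A2)] If $\emptyset\ne J\subsetneq N$, then $f_j(V_J)>0$ for some
$j\in J$.
\end{description}
By (A1), every $y\in\B(f_j)$ is nonpositive outside $V_j$ and has $y(V)=0$.
Hence
\begin{equation}\label{eq:sign}
y[J]\ge0\ \text{ if }j\in J,\qquad y[J]\le0\ \text{ if }j\notin J.
\end{equation}
A nonnegative \emph{price vector} $p\in\R^N$ defines the submodular function
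$f_p=\sum_jp_jf_j$ and the \emph{labels} $\ell_v(p)=g_vp_j$ for $v\in V_j$. We
call $p$ an \emph{equilibrium} if all its entries are positive and there are
bases $y_j\in\B(f_j)$ such that all level sets of $\ell(p)$ are tight for every
$y_j$ and
\begin{equation}\label{eq:balance}
\sum_{j\in N}p_j\,y_j[k]=0\qquad(k\in N).
\end{equation}
Positive multiples of an equilibrium are equilibria.

\begin{lemma}\label{lem:exist}
If a nonzero price vector $p$ with support $J$ satisfies $f_p(V_J)=0$, then
$J=N$. Moreover, an equilibrium exists.
\end{lemma}
\begin{proof}
By \eqref{eq:sign} we have $f_j(V_J)\ge0$ for $j\in J$, so the first claim
follows from (A2).

Map a point $p$ of the unit simplex to the set of all vectors with entries
$p_k-\epsilon\sum_jp_jy_j[k]$, where $y_j$ ranges over the maximizers of
$\ell(p)$ on $\B(f_j)$. For a sufficiently small fixed $\epsilon>0$, these
vectors lie in the simplex by \eqref{eq:sign}. The map has nonempty convex
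values and a closed graph. Kakutani's theorem gives a fixed point $p$, which
satisfies \eqref{eq:balance}. If $J$ is its support, then $V_J$ is a level set
of $\ell(p)$, and so $f_p(V_J)=\sum_jp_jy_j[J]=0$. Thus $J=N$.
\end{proof}

\begin{lemma}\label{lem:thin}
A thin flow with resetting can be computed from an equilibrium of an instance
with at most $|N|$ elements by one maximum flow computation and $O(|E|)$ further
operations. The functions of this instance can be evaluated in $O(|E|)$
operations.
\end{lemma}
\begin{proof}
Delete the nodes that cannot reach $t$, and add a resetting arc $(t,s)$ of
capacity $\lambda$. The resulting graph is strongly connected. Let $V$ be its
node set, with singleton blocks and $g=1$, so that $\ell(p)=p$. Define $f_j(X)$
as the capacity of the arcs with head $j$ that enter $X$, minus the capacity of
the resetting arcs with head $j$ that leave $X$. A resetting arc contributes a
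modular function, and any other arc contributes a directed cut function. Thus
$f_j$ is submodular and satisfies (A1). Strong connectivity gives (A2).

Let $p$ be an equilibrium with $p_s=1$. Give each arc $e=(k,j)$ the upper bound
$\nu_ep_j$. Its lower bound is $\nu_ep_j$ if it is resetting and zero otherwise.
By \eqref{eq:balance}, the function $f_p$ is nonnegative and vanishes on the
level sets of $p$. Nonnegativity is Hoffman's condition for a circulation $\xi$
within these bounds, and we find one by a maximum flow computation. Since $f_p$
vanishes on level sets, $\xi_e$ is at its upper bound if $p_k<p_j$ and at its
lower bound if $p_k>p_j$. Consequently
\begin{equation}\label{eq:rho}
\rho_e(p_k,\xi_e)\ge p_j,\quad\text{with equality if }\xi_e>0.
\end{equation}

Remove the added arc and put zero flow on the deleted arcs. Then $\xi$ is an
$s$--$t$ flow of value $\lambda$ in $G$. Set $\ell_j=p_j$ if $j=s$ or some flow
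enters $j$, and define the other labels by \eqref{eq:thin1} in topological
order. No arc leads from a deleted node into $V$. Induction using
\eqref{eq:rho} and the monotonicity of $\rho_e$ therefore gives $\ell\ge p$ on
$V$. Both ends of an arc with positive flow have $\ell=p$. Hence \eqref{eq:rho}
yields \eqref{eq:thin2}, and also \eqref{eq:thin1} at the nodes that receive
flow.
\end{proof}

Partial information about the order of the labels is recorded in a directed
graph $D=(V,F)$. A set is \emph{closed} if no arc of $D$ leaves it. A price
vector $p$ is \emph{consistent} if $\ell_u(p)\le\ell_v(p)$ for all $(u,v)\in F$,
that is, if the level sets of $\ell(p)$ are closed. For a positive consistent
$p$ and $x\in\R^V$, the pair $(p,x)$ is \emph{$\eta$-approximate} if
\begin{enumerate}
\item[(a)] $x(X)\le f_p(X)$ for every closed $X$, with equality for the level
sets of $\ell(p)$;
\item[(b)] $|x(U)|\le\eta$ whenever $U$ is both a union of blocks and a union
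of strongly connected components of $D$.
\end{enumerate}

An algorithm is \emph{strongly polynomial} if its number of arithmetic
operations, comparisons, and oracle calls is polynomial in the dimensions of
the input, and if on rational data it handles only numbers of polynomial
length. For an oracle, the input length includes the largest length of a
function value. The following tasks have strongly polynomial algorithms.
\begin{description}
\item[(T1)] Minimize a submodular function over the closed sets of a directed
graph that contain one given element and avoid
another~\cite{GLS,IFF,Iwata02}.
\item[(T2)] Find the componentwise greatest point of a nonempty polytope given
by inequalities that each have at most one positive and at most one negative
coefficient~\cite{Megiddo,DKNV}. Such a point always exists.
\item[(T3)] Given a polytope by inequalities and a point in it, find a vertex.
One repeatedly moves in the null space of the active constraints until another
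constraint becomes active.
\end{description}

\section{A Scaling Procedure}\label{sec:scale}

In this section $D$ is acyclic and admits a positive consistent price vector.
Assumption (A2) is not used. A linear ordering is \emph{consistent} if $v$
precedes $u$ whenever $(u,v)\in F$. The closed sets are exactly the initial
segments of consistent orderings.

\subsection{Algorithm Outline}

Let $R(v)$ be the set of elements reachable from $v$, including $v$, and let
$Q(v)$ be the set of elements from which $v$ is not reachable. The four sets
$R(v)$, $R(v)\setminus\{v\}$, $Q(v)$, and $Q(v)\cup\{v\}$ are closed. Put
\[
c_j(v)=\bigl(f_j(R(v))-f_j(R(v)\setminus\{v\})\bigr)
-\bigl(f_j(Q(v)\cup\{v\})-f_j(Q(v))\bigr).
\]
In a consistent ordering, the set of predecessors of $v$ lies between
$R(v)\setminus\{v\}$ and $Q(v)$. By submodularity $c_j(v)\ge0$, and two bases of
$f_j$ generated by consistent orderings differ at $v$ by at most $c_j(v)$.

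Fix a consistent ordering $L_0$, and let $a_j\in\B(f_j)$ be the base it
generates. With $a_p=\sum_jp_ja_j$ and $c_p=\sum_jp_jc_j$, define
\[
\sigma(p)=c_p(V)+\sum_{k\in N}\bigl|a_p[k]\bigr|.
\]
This function is positively homogeneous. If $y$ is an average of bases of $f_p$
generated by consistent orderings, then
\begin{equation}\label{eq:sigma}
\sum_{k\in N}\bigl|y[k]\bigr|\le\sigma(p).
\end{equation}
It is therefore easy to find an approximate pair with error $\sigma(p)$. Our aim
is to make the error smaller than $\sigma(p)$ by a polynomial factor. Rather
than decrease the capacities of the complete graph as in~\cite{IFF}, we keep
them equal to one and let the prices grow. The error stays below $2n^2$, and we
stop when $\sigma(p)$ exceeds
\[
M=2n^6.
\]
The next lemma provides starting prices that can grow by only a polynomial
factor before this happens.

\begin{lemma}\label{lem:start}
In strongly polynomial time we can find either
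\begin{enumerate}
\item[(i)] a nonzero consistent price vector $p$ with $\sigma(p)=0$, or
\item[(ii)] a positive consistent $p^0$ with $\sigma(p^0)\le1$ such that
$p\le n^4\sigma(p)\,p^0$ for every consistent price vector $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k\ne j$ put $b_{kj}=-a_j[k]\ge0$, and form a graph on $N$ with an arc
$(k,j)$ whenever $b_{kj}>0$. If this arc carries the flow $b_{kj}p_j$, the net
inflow at a node $i$ is $a_p[i]$. Call an arc \emph{internal} if it lies in a
strongly connected component and \emph{external} otherwise. By the
Perron--Frobenius theorem applied to each component, there is a positive vector
$\pi$ for which $b_{kj}\pi_j$ is a circulation on the internal arcs. We compute
one by Gaussian elimination.

Write $q_j=p_j/\pi_j$, and let $P$ be the set of consistent price vectors with
\begin{align*}
c_j(V)\,p_j&\le1 &&(j\in N),\\
b_{kj}\,p_j&\le1 &&((k,j)\text{ external}),\\
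b_{kj}\pi_j\,|q_k-q_j|&\le1 &&((k,j)\text{ internal}).
\end{align*}
All the inequalities describing $P$ have the form required in (T2). We claim
that, for consistent $p$,
\begin{equation}\label{eq:sandwich}
\sigma(p)\le n^{-2}\ \Longrightarrow\ p\in P\ \Longrightarrow\
\sigma(p)\le n^2.
\end{equation}

The net inflow at $k$ along internal arcs is $\sum_jb_{kj}\pi_j(q_k-q_j)$,
summed over the internal arcs leaving $k$. Two nodes are joined either by at
most two internal arcs or by one external arc. For $p\in P$, each unordered
pair of nodes thus contributes at most $2$ to $\sum_k|a_p[k]|$. Since
$c_p(V)\le n$, the second implication follows.

For the first, note that $c_j(V)p_j\le\sigma(p)$. An external arc $(k,j)$ enters
the set of nodes reachable from $j$, which no arc leaves. Its flow is therefore
at most $\sigma(p)$. It follows that the net inflow into any $J\subseteq N$
along internal arcs is at most $n^2\sigma(p)$. For every real $\theta$, this
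inflow equals
\[
\sum_{(k,j)\text{ enters }J}b_{kj}\pi_j(q_j-\theta)
+\sum_{(k,j)\text{ leaves }J}b_{kj}\pi_j(\theta-q_j),
\]
where both sums are over internal arcs. Given an internal arc $(k,j)$ with
$q_k\ne q_j$, take $\theta=q_k$. Let $J=\{i\mid q_i>\theta\}$ if $q_j>q_k$, and
$J=\{i\mid q_i\ge\theta\}$ otherwise. All terms are then nonnegative, and one of
them is $b_{kj}\pi_j|q_k-q_j|$. This proves \eqref{eq:sandwich}.

Apply (T2) to the intersection of the recession cone of $P$ with $[0,1]^N$. If
the result is nonzero, it satisfies (i) by \eqref{eq:sandwich}. Otherwise $P$ is
bounded, and (T2) gives its greatest point $\bar p$. This point is positive,
because $P$ contains a small multiple of any positive consistent vector. By
\eqref{eq:sandwich} and homogeneity, $p^0=\bar p/n^2$ satisfies (ii).
\end{proof}

\subsection{Algorithm Details}

The procedure \Scale\ in Figure~\ref{fig:scale} starts from the vector $p^0$ of
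Lemma~\ref{lem:start}(ii). It maintains prices $p$, with labels $\ell=\ell(p)$,
and linear orderings $L_1,\dots,L_M$. Let $y_j$ be the average of the $M$ bases
of $f_j$ that they generate. As in~\cite{Iwata02}, a large common denominator
for the weights spares us the reduction of the convex combination.

The procedure also maintains skew-symmetric functions
$\psi:V\times V\to\mathbf Z$ and $\varphi:N\times N\to\R$. Whenever we change an
entry of one of them, we change the transposed entry by the opposite amount.
Their boundaries are $\partial\psi(u)=\sum_v\psi(u,v)$ and
$\partial\varphi(j)=\sum_k\varphi(j,k)$. Put
\[
x=\sum_{j\in N}p_jy_j+\partial\psi,\qquad
z(k)=x[k]+\partial\varphi(k)\quad(k\in N).
\]
Note that $z(N)=0$. The invariants are as follows.
\begin{description}
\item[(I1)] Each $L_i$ is consistent and lists the elements by nonincreasing
label.
\item[(I2)] If $\psi(u,v)>0$, then $(u,v)\in F$ and $\ell_u=\ell_v$.
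\item[(I3)] $|\varphi(j,k)|\le1$ and $z(k)<3$ for all $j,k\in N$.
\end{description}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\begin{tabbing}
\quad\=\quad\=\kill
\Scale$(p^0)$:\\[3pt]
$p\gets p^0$, $\varphi\gets0$, $\psi\gets0$\\
Let each $L_i$ list $V$ by nonincreasing label, breaking ties by $L_0$.\\
\textbf{While} $\sigma(p)\le M$ \textbf{do}\\
\> $T\gets\{k\mid z(k)\ge2\}$\\
\> $W\gets$ the nodes that cannot reach $T$ along residual arcs\\
\> Perform the first applicable one of \Augment, \Shift, \Swap, \Raise.\\
\textbf{Return} $(p,x)$.
\end{tabbing}
\end{minipage}}
\caption{The scaling procedure.}\label{fig:scale}
\end{figure}

A pair $(j,k)$ of distinct nodes is a \emph{residual arc} if
$\varphi(j,k)\le0$. Let $T=\{k\mid z(k)\ge2\}$, and let $W$ be the set of nodes
that cannot reach $T$ along residual arcs. Then
\begin{equation}\label{eq:cut}
z(j)<2\quad(j\in W),\qquad \varphi(j,k)>0\quad(j\in W,\ k\notin W).
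\end{equation}
A pair $(u,v)$ with $u\in V_j$ and $v\in V_k$ is \emph{active} if $j\in W$,
$k\notin W$, and $\ell_u=\ell_v$. There are four operations.

\Augment\ applies if some node outside $W$ has $z\le0$. It increases $\varphi$
by one along a simple path of residual arcs from that node to $T$.

\Shift\ applies to an active pair with $(u,v)\in F$ or $\psi(u,v)<0$. It
increases $\psi(u,v)$ by one and decreases $\varphi(j,k)$ by one.

\Swap\ applies to an active pair if $u$ directly follows $v$ in some $L_i$. It
interchanges them in $L_i$. This increases $x(u)$ and decreases $x(v)$ by the
same nonnegative amount, which is then subtracted from $\varphi(j,k)$.

\Raise\ is performed when no other operation applies. Some node has $z\le0$, so
$W$ is then nonempty. We choose a direction $d\in\R^N$ such that, with
$y_d=\sum_jd_jy_j$,
\begin{equation}\label{eq:dir}
\begin{gathered}
\hat p\le d\le2\hat p,\qquad |y_d[k]|\le M\quad(k\in N),\\
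\ell_u(d)\le\ell_v(d)\quad\text{whenever }\ell_u\le\ell_v.
\end{gathered}
\end{equation}
Here $\hat p_j$ is the largest of $p^0_j,2p^0_j,4p^0_j,\dots$ that does not
exceed $p_j$. The choice $d=p$ is feasible by \eqref{eq:sigma}, and it would
suffice for counting operations. To keep the numbers short, we use (T3) to take
a vertex of the polytope \eqref{eq:dir}. Put
\[
\alpha_j=-\sum_{i\notin W}d_iy_i[j]\quad(j\in W),\qquad
\beta_k=-\sum_{i\in W}d_iy_i[k]\quad(k\notin W).
\]
These numbers are nonnegative by \eqref{eq:sign}. Let $A$ and $B$ be their
respective sums. For $j\in W$ put $\kappa_j=\alpha_j/A$ if $A>0$, and
$\kappa_j=1/|W|$ otherwise. The step length $\gamma$ is the least of
\[
\gamma_1=\frac1{2nM},\qquad \gamma_2=\frac1B,\qquad
\gamma_3=\min_{\substack{u\in V_W,\ v\notin V_W\\ \ell_u<\ell_v}}
\frac{\ell_v-\ell_u}{\ell_u(d)},
\]
where $1/0$ and an empty minimum are $+\infty$. The operation sets
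\[
p_j\gets p_j+\gamma d_j,\qquad
\varphi(j,k)\gets\varphi(j,k)-\gamma\kappa_j\beta_k
\qquad(j\in W,\ k\notin W).
\]

\subsection{Correctness and Complexity}

The first lemma shows that $\varphi$ absorbs almost all of a price change. Its
bound does not involve $A$ or $B$.

\begin{lemma}\label{lem:raise}
\Raise\ leaves $z$ unchanged outside $W$ and changes it by at most
$2nM\gamma\le1$ in the $1$-norm.
\end{lemma}
\begin{proof}
For $k\notin W$, the value $x[k]$ decreases by $\gamma\beta_k$ and
$\partial\varphi(k)$ increases by the same amount. For $j\in W$, the value
$x[j]$ increases by $\gamma(y_d[j]+\alpha_j)$ and $\partial\varphi(j)$ decreases
by $\gamma\kappa_jB$. Since $x(V)$ remains zero, we have $B=y_d[W]+A$. As
$\alpha_j=\kappa_jA$, the change of $z(j)$ is
\[
\gamma\bigl(y_d[j]-\kappa_j\,y_d[W]\bigr).
\]
The claim now follows from \eqref{eq:dir}.
\end{proof}

\begin{lemma}\label{lem:inv}
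Conditions \textup{(I1)--(I3)} hold throughout \Scale, and $(p,x)$ is always
$2n^2$-approximate.
\end{lemma}
\begin{proof}
The conditions hold initially, by \eqref{eq:sigma} and $\sigma(p^0)\le1$.
\Augment\ increases $\varphi$ only on residual arcs, and it increases $z$ only
at a node with $z\le0$. Thus it preserves (I3). Each of the other operations
decreases $\varphi(j,k)$ only for $j\in W$ and $k\notin W$. By \eqref{eq:cut}, a
decrease of at most one respects the capacities.

\Shift\ leaves $z$ unchanged, and it preserves (I2) because $\psi$ is integral.
When \Swap\ is performed, \Shift\ does not apply, so $(u,v)\notin F$ and the new
ordering is consistent. The amount moved is therefore at most
$c_p(u)/M\le\sigma(p)/M\le1$, and again $z$ is unchanged.

For \Raise, condition (I3) follows from $\gamma\kappa_j\beta_k\le\gamma B\le1$,
Lemma~\ref{lem:raise}, and \eqref{eq:cut}. Inequalities and equalities between
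labels in $V_W$ are preserved by \eqref{eq:dir}. Since \Swap\ does not apply,
each $L_i$ places the elements of $V_W$ first among those of any given label.
Since $\gamma\le\gamma_3$, no element of $V_W$ overtakes an element with a
larger label. This proves (I1). Since \Shift\ does not apply, (I2) implies that
$\psi$ vanishes between $V_W$ and its complement. Hence (I2) is preserved as
well.

By (I1), the vector $p$ is consistent, and the level sets of $\ell$ are tight
for the base $\sum_jp_jy_j$ of $f_p$. By (I2), we have $\partial\psi(X)\le0$ for
closed $X$, with equality for level sets. This gives (a). For $J\subseteq N$,
condition (I3) and $z(N)=0$ give
\[
|x[J]|\le|z(J)|+|\partial\varphi(J)|\le3n+n^2/4\le2n^2,
\]
which is (b).
\end{proof}

\begin{theorem}\label{th:scale}
\Scale\ returns a $2n^2$-approximate pair $(p,x)$ with $\sigma(p)>M$ after
$O(n^5M^2\log n)$ iterations, and it runs in strongly polynomial time.
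\end{theorem}
\begin{proof}
Prices never decrease, and Lemma~\ref{lem:start} gives $p\le n^4Mp^0$ at the
start of every iteration. Since $d\ge p/2$, each \Raise\ multiplies some price
by at least $1+\gamma/2\ge e^{\gamma/4}$. The sum $\Gamma$ of all step lengths
is therefore at most $4n\ln(n^4M)+1=O(n\log n)$. In particular, at most
$2nM\Gamma$ raises have $\gamma=\gamma_1$.

The quantity $\sum_k\max\{0,z(k)-1\}$ is initially zero. \Augment\ decreases it
by one, \Shift\ and \Swap\ preserve it, and \Raise\ increases it by at most
$2nM\gamma$. Hence there are at most $2nM\Gamma=O(n^2M\log n)$ augmentations.

Between augmentations, $z$ is constant outside $W$, and so is $\varphi$ on pairs
of nodes outside $W$. A residual path to $T$ uses only such nodes. Thus $W$ can
only shrink, and it takes $O(n)$ values. Consider a period without augmentations
in which $W$ is constant.
\begin{itemize}
\item A \Shift\ makes $(j,k)$ residual and ends the period.
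\item A \Swap\ reduces the number of triples $(i,u,v)$ in which $u\in V_W$ comes
after $v\notin V_W$ in $L_i$. There are at most $Mn^2$ of these.
\item A \Raise\ with $\gamma=\gamma_2$ subtracts one from
$\sum_{j\in W,k\notin W}\varphi(j,k)$. This sum never increases and stays
between $0$ and $n^2$.
\item A \Raise\ with $\gamma=\gamma_3$ reduces the number of pairs $u\in V_W$,
$v\notin V_W$ with $\ell_u<\ell_v$, which never increases.
\end{itemize}
Apart from raises with $\gamma=\gamma_1$, the period has $O(Mn^2)$ iterations.
This proves the bound on the number of iterations. Each of them takes a number
of operations polynomial in $n$.

It remains to bound the lengths of the numbers. The coefficients in
\eqref{eq:dir} are formed from $g$, $p^0$, powers of two up to $n^4M$, and sums
of polynomially many function values. Their lengths have a polynomial bound
that is independent of the current $p$. The same then holds for the vertex $d$
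and for $\alpha,\beta,\kappa,\gamma_1,\gamma_2$. Once the minimizing pair is
fixed, $\gamma_3$ is linear in $p$. Thus every \Raise\ applies to $p$ an affine
map whose coefficients obey one fixed polynomial length bound. A composition of
polynomially many such maps keeps $p$ of polynomial length. The entries of
$\varphi$ are sums of polynomially many numbers of polynomial length, and those
of $\psi$ are bounded by the number of iterations.
\end{proof}

\section{A Strongly Polynomial-Time Algorithm}\label{sec:strong}

Call a pair $(u,v)$ \emph{compatible} if $\ell_u(p^*)\le\ell_v(p^*)$ for every
equilibrium $p^*$. The algorithm maintains a graph $D=(V,F)$ of compatible
pairs, which may now contain cycles. New pairs come from a proximity lemma. An
approximate equilibrium need not have prices close to those of an exact one, so
the lemma concerns level sets instead. We begin with a comparison of two bases.

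\begin{lemma}\label{lem:stair}
Let $f$ be submodular with $f(\emptyset)=f(V)=0$, and let the level sets of
$\ell,\ell^*\in\R^V$ be closed. Suppose that $x$ and $x'$ are bounded above by
$f$ on closed sets, with equality on the level sets of $\ell$ and $\ell^*$,
respectively. Then $x(Z)\le x'(Z)$ for every $Z\subseteq V$ with the property
\begin{equation}\label{eq:stair}
v\in Z,\quad \ell^*_u\ge\ell^*_v,\quad \ell_u\le\ell_v
\quad\Longrightarrow\quad u\in Z.
\end{equation}
\end{lemma}
\begin{proof}
Let $\emptyset=Y_0\subset\dots\subset Y_m=V$ be the level sets of $\ell$. For
$1\le i\le m$, let $X_i$ be the smallest level set of $\ell^*$ containing
$Z\cap Y_i$, and put $X_{m+1}=V$. The $X_i$ form an increasing sequence. By
\eqref{eq:stair}, the sets $Z$ and $X_i$ agree on $Y_i\setminus Y_{i-1}$.
Hence $Z$ is the disjoint union of the sets
$Z_i=X_i\cap(Y_i\setminus Y_{i-1})$, and $V\setminus Z$ is the disjoint union of
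the sets $Z_i'=(X_{i+1}\setminus X_i)\cap Y_i$.

Both $Y_{i-1}\cup Z_i=Y_{i-1}\cup(X_i\cap Y_i)$ and
$X_i\cup Z'_i=X_i\cup(X_{i+1}\cap Y_i)$ are closed. The hypotheses and
submodularity give
\begin{align*}
x(Z_i)&\le f(Y_{i-1}\cup Z_i)-f(Y_{i-1})
\le f(X_i\cap Y_i)-f(X_i\cap Y_{i-1}),\\
x'(Z'_i)&\le f(X_i\cup Z'_i)-f(X_i)
\le f(X_{i+1}\cap Y_i)-f(X_i\cap Y_i).
\end{align*}
The right-hand sides telescope to $f(V)-f(\emptyset)=0$. Thus
$x(Z)+x'(V\setminus Z)\le0$, and the claim follows from $x'(V)=0$.
\end{proof}

\begin{lemma}\label{lem:prox}
Let the arcs of $D$ be compatible, and let $(p,x)$ be $\eta$-approximate.
\begin{enumerate}
\item[(i)] For every equilibrium $p^*$ and every level set $X$ of $\ell(p^*)$,
we have $f_p(X)-x(X)\le n\eta$.
\item[(ii)] If $\eta=0$, then $p$ is an equilibrium.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p^*$ be any equilibrium, with bases $y_j^*$. One exists by
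Lemma~\ref{lem:exist}. Put $\ell=\ell(p)$, $\ell^*=\ell(p^*)$,
$x'=\sum_jp_jy_j^*$, and $w=x'-x$. Then $x'\in\B(f_p)$, and the level sets of
$\ell^*$ are tight for it. By Lemma~\ref{lem:stair}, we have $w(Z)\ge0$ whenever
$Z$ satisfies \eqref{eq:stair}.

Let $\emptyset=U_0\subset\dots\subset U_m=V$ be the level sets of the ratio
$\ell^*_v/\ell_v$, and call $\Lambda_i=U_i\setminus U_{i-1}$ a \emph{layer}. The
ratio is constant on blocks and on strongly connected components of $D$, so
$|x(U_i)|\le\eta$. For $0<i<m$, choose $\theta>0$ strictly between its values on
$\Lambda_i$ and $\Lambda_{i+1}$. By \eqref{eq:balance},
\begin{equation}\label{eq:theta}
0=\sum_jp_j^*\,y_j^*(U_i)
=\theta\,x'(U_i)+\sum_j(p_j^*-\theta p_j)\,y_j^*(U_i).
\end{equation}
Every term of the last sum is nonnegative by \eqref{eq:sign}. Hence
$x'(U_i)\le0$. Since $U_i$ satisfies \eqref{eq:stair}, we obtain
$0\le w(U_i)\le\eta$. This also holds for $i=0$ and $i=m$.

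Let $X$ be a level set of either $\ell$ or $\ell^*$. If $\ell^*_u\ge\ell^*_v$
and $\ell_u\le\ell_v$, then either $u$ lies in an earlier layer than $v$, or
both inequalities are equalities. Therefore $U_{i-1}\cup(X\cap\Lambda_i)$ and
$U_i\setminus(X\cap\Lambda_i)$ both satisfy \eqref{eq:stair}. It follows that
\[
-\eta\le-w(U_{i-1})\le w(X\cap\Lambda_i)\le w(U_i)\le\eta,
\]
and so $|w(X)|\le n\eta$. For a level set of $\ell^*$ we have
$w(X)=f_p(X)-x(X)$, which proves (i).

Now let $\eta=0$. Every level set $X$ of $\ell$ satisfies
$x'(X)=x(X)=f_p(X)$, and hence is tight for every $y_j^*$. We also have
$x'(U_i)=0$, so \eqref{eq:theta} forces $y_j^*(U_i)=0$ for all $i$ and $j$. As
$y_j^*$ is nonpositive outside $V_j$, it vanishes outside the layer containing
$V_j$. Consequently
\[
\sum_jp_j\,y_j^*[k]=\frac{p_k}{p_k^*}\sum_jp_j^*\,y_j^*[k]=0\qquad(k\in N).
\]
Thus $p$ is an equilibrium with the same bases $y_j^*$.
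\end{proof}

To apply Section~\ref{sec:scale}, we contract the cycles of $D$. Join two nodes
if their blocks meet a common strongly connected component of $D$, and call the
resulting connected sets of nodes \emph{groups}. The requirement that labels be
constant on each strongly connected component determines the prices up to one
factor per group. It is satisfied by every equilibrium, so a graph search finds
a positive solution $r\in\R^N$.

The \emph{contracted instance} has the strongly connected components as
elements and the groups as nodes. A component $C$ has $g_C=\ell_v(r)$ for any
$v\in C$. A group $J$ has the function $\sum_{j\in J}r_jf_j$, restricted to
unions of components. Assumption (A1) is inherited, because
$f_j(C)\le\sum_{v\in C}f_j(\{v\})$. The contracted graph is acyclic, and any
equilibrium gives a positive consistent vector for it.

Prices $\bar p$ of the contracted instance \emph{lift} to $p_j=r_j\bar p_J$ for
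$j\in J$. This preserves the labels and the values of $f_p$ on closed sets. A
vector on the components lifts by placing each value on one element of its
component. Lifting takes $\eta$-approximate pairs to $\eta$-approximate pairs,
and we use the same notation for both.

The next lemma bounds a nonnegative submodular function by its minima over
pairs, in the manner of~\cite{DDSSS}. For elements $u,v$ of the contracted
instance with $v\notin R(u)$, put
\[
\mu(u,v)=\min\{f_p(X)-x(X)\mid X\text{ closed},\ u\in X,\ v\notin X\}.
\]

\begin{lemma}\label{lem:pair}
Let $(p,x)$ be the output of \Scale\ on the contracted instance. Then some pair
with $v\notin R(u)$ has $\mu(u,v)>2n^3$. Any original elements representing such
$u$ and $v$ form a compatible pair.
\end{lemma}
\begin{proof}
If $\mu(u,v)>2n^3$, then Lemma~\ref{lem:prox}(i) with $\eta=2n^2$ shows that no
level set of equilibrium labels contains $u$ without $v$. This is the second
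claim.

Suppose that $\mu(u,v)\le2n^3$ for all pairs, and let $X_{uv}$ attain the
minimum. On closed sets the function $h=f_p-x$ is nonnegative and submodular,
and hence subadditive under both union and intersection. It vanishes at
$\emptyset$ and $V$. Every other closed set $X$ equals
$\bigcup_{u\in X}\bigcap_{v\notin X}X_{uv}$, and so
\[
0\le h(X)\le\frac{n^2}{4}\cdot2n^3=\frac{n^5}{2}.
\]
If $v\notin X$ and both $X$ and $X\cup\{v\}$ are closed, it follows that
$f_p(X\cup\{v\})-f_p(X)$ differs from $x(v)$ by at most $n^5/2$. Thus
$c_p(v)\le n^5$ and $|a_p(v)-x(v)|\le n^5/2$. Together with $|x[k]|\le2n^2$,
this gives
\[
\sigma(p)\le n^6+n^6/2+2n^3\le2n^6=M,
\]
contrary to Theorem~\ref{th:scale}.
\end{proof}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\begin{tabbing}
\quad\=\quad\=\kill
\texttt{Input:} an instance satisfying (A1) and (A2)\\
\texttt{Output:} an equilibrium\\[3pt]
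$F\gets\emptyset$\\
\textbf{Repeat}\\
\> Form the contracted instance and apply Lemma~\ref{lem:start} to it.\\
\> \textbf{If} case (i) occurs \textbf{then return} the lift of $p$.\\
\> $(p,x)\gets{}$\Scale$(p^0)$\\
\> Use (T1) to find $u$ and $v\notin R(u)$ with $\mu(u,v)>2n^3$.\\
\> Add to $F$ a pair of original elements representing $(u,v)$.
\end{tabbing}
\end{minipage}}
\caption{The algorithm for an exact equilibrium.}\label{fig:main}
\end{figure}

\begin{theorem}\label{th:main}
The algorithm in Figure~\ref{fig:main} computes an equilibrium of any instance
satisfying \textup{(A1)} and \textup{(A2)} in strongly polynomial time. In
particular, a thin flow with resetting can be computed in strongly polynomial
time.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:pair}, every round except the last adds a compatible pair that
enlarges the reachability relation of $D$. There are thus at most $n^2$ rounds.
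Each round depends only on the input and on $F$, so no numbers are carried over.
It is strongly polynomial by Lemma~\ref{lem:start}, Theorem~\ref{th:scale}, and
(T1).

In the last round, $p$ is nonzero and consistent, and $\sigma(p)=0$. Since
$c_p=0$, all consistent orderings generate the same base $a_p$. Hence
$f_p(X)=a_p(X)$ for every closed $X$. Moreover, $a_p$ sums to zero on every
block of the contracted instance. Let $J$ be the support of the lifted prices.
The set $V_J$ is closed and is a union of such blocks, so $f_p(V_J)=0$. By
Lemma~\ref{lem:exist}, all prices are positive. The lift of $(p,a_p)$ is
therefore $0$-approximate, and Lemma~\ref{lem:prox}(ii) shows that the output is
an equilibrium. The last assertion follows from Lemma~\ref{lem:thin}.
\end{proof}

\section{Concluding Remarks}\label{sec:end}

Thin flows need only singleton blocks and $g=1$. The general form of
Theorem~\ref{th:main} covers exchange markets with spending constraint
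utilities, as we now show.

Let $N$ be a set of goods. Agent $i$ owns a share $\omega_{ij}\ge0$ of good $j$,
where $\sum_i\omega_{ij}=1$, and has her own finite set $K_i$ of
\emph{segments}. A segment $k$ specifies a good $j(k)$, a utility rate
$\tau_k>0$, and a limit $b(k)>0$, with $b(K_i)\ge1$. At prices $p$, the agent
spends her income $\sum_j\omega_{ij}p_j$ on segments in nonincreasing order of
$\tau_k/p_{j(k)}$, using at most the fraction $b(k)$ of it on segment $k$. A
market equilibrium consists of positive prices and such spending for which the
money spent on each good equals its price. Call the market \emph{connected} if,
for every $\emptyset\ne J\subsetneq N$, some owner of a good in $J$ has a
segment for a good outside $J$.

\begin{theorem}
An equilibrium of a connected exchange market with spending constraint
utilities can be computed in strongly polynomial time.
\end{theorem}
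\begin{proof}
Let the block $V_j$ consist of the good $j$ and all segments for it. Put $g_j=1$
for goods and $g_k=1/\tau_k$ for segments, and define
\[
h_i(X)=\min\{0,\ b(K_i\setminus X)-1\},\qquad
f_j(X)=|X\cap\{j\}|+\sum_i\omega_{ij}h_i(X).
\]
These functions are submodular. Assumption (A1) is immediate, and (A2) is
connectivity. The bases of $h_i$ are the vectors $-q$ with $q$ supported on
$K_i$, $0\le q\le b$, and $q(K_i)=1$. Such a base maximizes $\ell(p)$ exactly
when $q$ is a greedy division of income for agent $i$.

The base polyhedron of a sum is the sum of the base
polyhedra~\cite{Fujishige}. At an equilibrium $p$ of the instance, we may
therefore write $y_j=\chi_j-\sum_i\omega_{ij}q^{ij}$, where $\chi_j$ is the unit
vector at $j$ and each $q^{ij}$ is greedy. The spending vector
$\sum_j\omega_{ij}p_jq^{ij}$ is the income of agent $i$ times a convex
combination of greedy divisions, so it is admissible. Equation
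\eqref{eq:balance} says that every good receives its price. Once $p$ is known,
finding such spending is a transportation problem with bounds, which one
maximum flow computation solves.
\end{proof}

Our analysis gives $O(n^{19}\log n)$ iterations of \Scale\ in total. We chose
the parameters for short proofs, and a practical bound for thin flows remains to
be found.

Finally, Theorem~\ref{th:main} bounds the work in one phase of a Nash flow over
time. It does not bound the number of phases, which can be exponential in the
size of the network~\cite{CCO}.

\begin{thebibliography}{99}

\bibitem{BGH} X. Bei, J. Garg, and M. Hoefer:
Ascending-price algorithms for unknown markets,
\textit{ACM Trans. Algorithms}, \textbf{15} (2019), Article 37.

\bibitem{CCL} R. Cominetti, J. Correa, and O. Larr\'e:
Dynamic equilibria in fluid queueing networks,
\textit{Oper. Res.}, \textbf{63} (2015), 21--34.

\bibitem{CCO} R. Cominetti, J. Correa, and N. Olver:
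Long-term behavior of dynamic equilibria in fluid queuing networks,
\textit{Oper. Res.}, \textbf{70} (2022), 516--526.

\bibitem{DKNV} D. Dadush, Z. K. Koh, B. Natura, and L. A. V\'egh:
An accelerated Newton--Dinkelbach method and its application to two variables
per inequality systems, \textit{Math. Oper. Res.}, \textbf{48} (2023),
1934--1958.

\bibitem{DDSSS} N. R. Devanur, S. Dughmi, R. Schwartz, A. Sharma, and M. Singh:
On the approximation of submodular functions, preprint, 2013.

\bibitem{DV} N. R. Devanur and V. V. Vazirani:
The spending constraint model for market equilibrium: algorithmic, existence
and uniqueness results, \textit{Proc. 36th ACM Symposium on Theory of
Computing} (2004), 519--528.

\bibitem{DM} R. Duan and K. Mehlhorn:
A combinatorial polynomial algorithm for the linear Arrow--Debreu market,
\textit{Inform. Comput.}, \textbf{243} (2015), 112--132.

\bibitem{Edmonds} J. Edmonds:
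Submodular functions, matroids, and certain polyhedra,
\textit{Combinatorial Structures and Their Applications},
Gordon and Breach, 1970, 69--87.

\bibitem{FIM} L. Fleischer, S. Iwata, and S. T. McCormick:
A faster capacity scaling algorithm for minimum cost submodular flow,
\textit{Math. Programming}, \textbf{92} (2002), 119--139.

\bibitem{Fujishige} S. Fujishige:
\textit{Submodular Functions and Optimization}, 2nd ed., Elsevier, 2005.

\bibitem{GV} J. Garg and L. A. V\'egh:
A strongly polynomial algorithm for linear exchange markets,
\textit{Oper. Res.}, \textbf{71} (2023), 487--505.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver:
\textit{Geometric Algorithms and Combinatorial Optimization},
Springer-Verlag, 1988.

\bibitem{Iwata97} S. Iwata:
A capacity scaling algorithm for convex cost submodular flows,
\textit{Math. Programming}, \textbf{76} (1997), 299--308.

\bibitem{Iwata02} S. Iwata:
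A fully combinatorial algorithm for submodular function minimization,
\textit{J. Combinatorial Theory}, \textbf{B84} (2002), 203--212.

\bibitem{IFF} S. Iwata, L. Fleischer, and S. Fujishige:
A combinatorial strongly polynomial algorithm for minimizing submodular
functions, \textit{J. ACM}, \textbf{48} (2001), 761--777.

\bibitem{Kaiser} M. Kaiser:
Computation of dynamic equilibria in series-parallel networks,
\textit{Math. Oper. Res.}, \textbf{47} (2022), 50--71.

\bibitem{KS} R. Koch and M. Skutella:
Nash equilibria and the price of anarchy for flows over time,
\textit{Theory Comput. Syst.}, \textbf{49} (2011), 71--97.
Preliminary version in SAGT 2009.

\bibitem{Megiddo} N. Megiddo:
Towards a genuinely polynomial algorithm for linear programming,
\textit{SIAM J. Comput.}, \textbf{12} (1983), 347--353.

\bibitem{OSV} N. Olver, L. Sering, and L. Vargas Koch:
Continuity, uniqueness and long-term behavior of Nash flows over time,
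\textit{Proc. 62nd IEEE Symposium on Foundations of Computer Science} (2021),
851--860.

\bibitem{Vegh} L. A. V\'egh:
A strongly polynomial algorithm for a class of minimum-cost flow problems with
separable convex objectives, \textit{SIAM J. Comput.}, \textbf{45} (2016),
1729--1761.

\end{thebibliography}
\end{document}
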